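\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newcommand{\abs}[1]{\left\lvert{#1}\right\rvert}
\newcommand{\norm}[1]{\left\|{#1}\right\|}
\newcommand{\floor}[1]{\lfloor{#1}\rfloor}
\newcommand{\til}{\widetilde}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\sm}{\setminus}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title[Zero entropy systems on arbitrary manifolds]
{Smooth systems of zero entropy have models on every manifold of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
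We prove that an ergodic $C^\infty$ volume-preserving diffeomorphism of a closed $k$-manifold which has zero entropy is measurably isomorphic to a $C^\infty$ volume-preserving diffeomorphism of any closed connected manifold whose dimension is large enough in terms of $k$. Thus, for zero entropy and in large dimension, the existence of a smooth model does not depend on the topology of the phase space.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed manifold. By a \emph{volume} on $M$ we mean a probability measure with a positive $C^\infty$ density. An invertible measure-preserving transformation has a \emph{smooth model} on $M$ if it is measurably isomorphic to a $C^\infty$ diffeomorphism of $M$ which preserves a volume. If $M$ is connected, the choice of the volume is irrelevant by Moser's theorem \cite{moser}.

The smooth realization problem, which goes back to von Neumann (see \cite{fw}), asks which ergodic transformations have a smooth model on some manifold. Finite entropy is necessary, and it was shown recently that even zero entropy is not sufficient \cite{openai-model}. A second problem is what Fayad and Katok \cite{fk} call \emph{phase space dependence}: given a system that has a smooth model, on which manifolds does it have one? They record the general belief that, apart from exceptions in low dimension, the topology of the manifold has no influence.

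The evidence for this belief concerns particular systems and properties. Ergodic flows exist on every manifold of dimension at least three \cite{anosov}, and Bernoulli diffeomorphisms exist on every manifold of dimension at least two \cite{katok, bfk, dp}. On manifolds with a circle action, the method of Anosov and Katok \cite{ak} gives models of other systems, such as Liouville rotations \cite{fsw}. In each case the system is built together with its model. We know of no earlier result that moves a given smooth system to an arbitrary manifold.

In this article we confirm the belief for all systems of zero entropy, provided that the dimension is large.

\begin{theorem}\label{th:main}
Let $T$ be a $C^\infty$ diffeomorphism of a closed manifold $N$ of dimension $k\geq 1$, which preserves a volume $\mu$, is ergodic, and has zero metric entropy. Let $M$ be any closed connected manifold, endowed with a volume, such that
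$$\dim M\geq (k+11)(k+12)+11.$$
Then there is a $C^\infty$ volume-preserving diffeomorphism $f\colon M\to M$, isotopic to the identity, which is measurably isomorphic to $T$. If $N$ is orientable and $T$ preserves orientation, it suffices that $\dim M\geq (k+1)(k+2)+11$.
\end{theorem}

Nothing is assumed about the complexity or the arithmetic properties of $T$. In particular, a system of zero entropy has a smooth model if and only if it has one on some sphere. As another example, a $C^\infty$ volume-preserving diffeomorphism of $\T^3$ with simple Lebesgue spectrum is constructed in \cite{openai-banach}. Such a map is ergodic and has zero entropy, so we obtain the following.

\begin{corollary}
Every closed connected manifold of dimension at least $221$ carries a $C^\infty$ volume-preserving diffeomorphism with simple Lebesgue spectrum.
\end{corollary}

Our starting point is the idea used by Koropecki and Tal \cite{kt}, following Katok \cite{katok}, to produce sublinear diffusion on the torus. One embeds a convenient domain as an open set of full measure, with no control on its frontier, and makes the dynamics so flat near that frontier that it extends as the identity. Their domain is a disk. Ours must contain the suspension of $T$, so we need the following version. Here $P$ is the open unit ball of $\R^l$, with $l\geq 2$, and $\eta(p)=\abs{p}^l$.

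\begin{theorem}\label{th:domain}
Let $\Sigma$ be a closed connected orientable manifold with a volume, and let $X_1,\dots,X_n$ be smooth vector fields on $W=\Sigma\times P$. Suppose that $W$ is diffeomorphic to an open subset of a closed connected manifold $M$ with a volume. Then there are a diffeomorphism identifying $W$ with an open set $U\subset M$, and a smooth function $v_0\colon[0,1)\to(0,\infty)$, such that
\begin{enumerate}
\item $U$ has full measure, and the identification preserves the normalized volumes;
\item each field $v_0(\eta)X_i$, extended by zero, is $C^\infty$ on $M$;
\item $v_0=2$ near $0$, $v_0=1$ on some open interval, and $\int_0^1v_0=1$;
\item $v_0$ tends to $0$ at $1$, and is constant on each of a sequence of open intervals converging to $1$.
\end{enumerate}
\end{theorem}

Running the suspension flow of $T$ in $U$ with speed $v_0$ does not give a model of $T$, for two reasons: the speed is wrong, and $W$ has many coordinates besides those of $N$. We remove both defects by successive conjugations, as in \cite{ak, anosov}. The speed is corrected by making orbits recover near the center of $P$ the time that they lose near its boundary. The extra coordinates are exchanged with very distant digits of the coordinate in $N$, so that they become functions of it. Reading these digits must be done with an exponentially small perturbation, which is then magnified by a geodesic flow. Zero entropy is what leaves enough time for this. The device of magnifying a small perturbation by conjugation is borrowed from \cite{avila, bgh}.

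Two limitations should be pointed out. We do not treat positive entropy, and we have no reason to think that the bounds on the dimension are close to optimal.

\section{Notations}

We write $\T^n=\R^n/\Z^n$, and $\exp Z$ for the time-one map of a vector field $Z$. All volumes are normalized. The map $\eta$ sends the volume of $P$ to Lebesgue measure. An interval $A\subset(0,1)$ is identified with the shell $\eta^{-1}(A)\subset P$, so its length $\abs{A}$ is also the volume of the shell.

We let $R$ be the unit tangent bundle of a closed orientable hyperbolic surface, with points denoted by $\varrho$. The generators $\fu$ and $\fa$ of its horocycle and geodesic flows are divergence-free, the flow of $\fu$ is ergodic, and
\begin{equation}\label{eq:magnify}
\exp(\tau\fa)\exp(t\fu)\exp(-\tau\fa)=\exp(e^\tau t\fu).
\end{equation}

For a diffeomorphism $B$, we denote by $\norm{B}_r\geq 1$ the larger of the $C^r$ norms of $B$ and $B^{-1}$. We use the following standard estimates, where $C$ depends on $r$ and on the manifold. First, $\norm{\exp Z}_r\leq \exp(C+C\norm{Z}_{C^r})$. Second, $d_{C^r}(\exp Z,\id)\leq C\norm{Z}_{C^r}$ if $\norm{Z}_{C^r}\leq 1$. Third, for $f$ and $g$ in a fixed $C^r$-bounded set,
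\begin{equation}\label{eq:conj}
d_{C^r}(BfB^{-1},BgB^{-1})\leq C\norm{B}_{r+1}^C\,d_{C^r}(f,g).
\end{equation}

\section{Theorem \ref{th:domain}: construction of the domain $U$}

Let $W_j=\Sigma\times\{\abs{p}\leq 1-1/j\}$ for $j\geq 2$, and let $e_2\colon W\to M$ be an open embedding. Suppose that an open embedding $e_j$ has been defined. The set $O=M\sm e_j(W_j)$ is connected, since $e_j(W_j)$ is a tubular neighborhood of a submanifold of codimension at least two. Choose finitely many disjoint closed balls in $O$ which cover all of $O$ except for a set of measure less than $1/j$. There is a diffeomorphism $h$, compactly supported in $O$, which carries these balls into $e_j(W_{j+1}\sm W_j)$. Put $e_{j+1}=h^{-1}e_j$.

Then $e_{j+1}=e_j$ on $W_j$, and $e_{j+1}(W_{j+1})$ has measure greater than $1-1/j$. The limit of the maps $e_j$ is therefore a diffeomorphism from $W$ onto an open set $U$ of full measure. By the theorem of Greene and Shiohama \cite{gs}, two volume forms with the same finite total mass on a connected oriented manifold differ by a diffeomorphism. So we may assume that the identification preserves volume, which gives (1).

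Next choose $\eta_1<\eta_1'<\eta_2<\eta_2'<\cdots$ tending to $1$, and smooth functions $b_j\geq 0$ equal to $1$ on $[0,\eta_j]$ and to $0$ on $[\eta_j',1)$. The fields $b_j(\eta)X_i$ have compact support in $U$. Take $0<c_j<2^{-j}$ such that $c_j\norm{b_j(\eta)X_i}_{C^j(M)}<2^{-j}$ for all $i$. The function $\sum_jc_jb_j$ satisfies (2) and (4), and we obtain (3) by modifying it on a compact subset of $[0,1)$. \qed

\section{Orbits of a diffeomorphism with zero entropy}

From now on $T$ is as in Theorem \ref{th:main}. We begin with a standard distortion estimate.

\begin{lemma}\label{lem:dist}
Let $g$ be a diffeomorphism of a closed manifold and let $r\geq 1$. There is $C$ such that the following holds for all large $\Gamma$. If $n\leq\Gamma$ and $\norm{Dg^{j-i}(g^ix)}\leq\Gamma$ for $0\leq i\leq j\leq n$, then on the ball $B(x,\Gamma^{-4})$ the maps $g^i$, $0\leq i\leq n$, are $2\Gamma$-Lipschitz and their derivatives of order at most $r$ are bounded by $\Gamma^C$.
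\end{lemma}

\begin{proof}
Use normal coordinates centered at the points $g^ix$. Let $P_{i,j}$ and $P'_{i,j}$ be the derivatives of $g^{j-i}$ at $g^ix$ and at $g^ix'$, where $x'$ is in the ball. Then
$$P'_{i,j}=P_{i,j}+\sum_{i\leq h<j}P_{h+1,j}\bigl(Dg(g^hx')-Dg(g^hx)\bigr)P'_{i,h}.$$
Assume that $\norm{P'_{i,h}}\leq 2\Gamma$ throughout the ball for $h<j$. Then $d(g^hx',g^hx)\leq 2\Gamma^{-3}$, so the sum is bounded by a constant, and $\norm{P'_{i,j}}\leq2\Gamma$. By the chain rule, a derivative of order $r$ of $g^i$ is a sum of $O(n^{r-1})$ terms. Each is a product of a bounded number of factors, which are derivatives of $g$ or maps $P'_{i,j}$.
\end{proof}

We say that $x\in N$ is \emph{$(L,m)$-good} if, for all distinct integers $i,j\in[-L,L]$,
$$\norm{DT^{j-i}(T^ix)}\leq e^m\quad\text{and}\quad d(T^ix,T^jx)\geq e^{-m}.$$
We need scales with $L$ much larger than $m$ at which points are good. Since $T$ may be extremely close to periodic on large sets, we do not claim that most points are good at a common scale. The following weaker statement will suffice.

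\begin{lemma}\label{lem:scales}
There are sequences of positive integers $(L_n)$ and $(m_n)$ with
\begin{equation}\label{eq:scales}
L_n\leq m_n^2\quad\text{and}\quad \min\{m_n,\,L_n/m_n\}\geq\exp\exp L_{n-1},
\end{equation}
such that almost every point is $(L_n,m_n)$-good for infinitely many $n$.
\end{lemma}

\begin{proof}
By Pesin's entropy formula \cite{pesin} and the preservation of volume, all Lyapunov exponents vanish. Hence, for almost every $x$,
\begin{equation}\label{eq:subexp}
\max_{\abs{i},\abs{j}\leq n}\norm{DT^{j-i}(T^ix)}=e^{o(n)}.
\end{equation}
Let $\Delta_n(x)=d(T^nx,x)$, which is positive almost everywhere. The set of points with $\limsup_n-\frac1n\log\Delta_n(x)>0$ is invariant, so its measure is $0$ or $1$.

\emph{Case 1: the measure is $0$.} Fix an integer $\Theta$ and a typical point $x$. For large $m$ we have $\Delta_n(x)>e^{-m/2}$ whenever $1\leq n\leq 2\Theta m$, and the maximum in (\ref{eq:subexp}) for $n=\Theta m$ is at most $e^{m/10}$. If $d(T^ix,T^jx)<e^{-m}$ with $-\Theta m\leq i<j\leq\Theta m$, then applying $T^{-i}$ and Lemma \ref{lem:dist} gives $\Delta_{j-i}(x)\leq e^{-m/2}$, a contradiction. So $x$ is $(\Theta m,m)$-good for all large $m$. Given $L_{n-1}$, take $\Theta\geq\exp\exp L_{n-1}$, then $m_n\geq\Theta$ such that the $(\Theta m_n,m_n)$-good points have measure at least $1-2^{-n}$, and put $L_n=\Theta m_n$. The Borel--Cantelli lemma concludes this case.

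\emph{Case 2: the measure is $1$.} We compute in the charts of a finite atlas. Let $E_{n,\ell}$ be the set of points $x$ such that $T^n$ has $C^2$ norm at most $e^{\ell/100}$ on $B(x,e^{-\ell/100})$, while
$$\Delta_n(x)\leq e^{-\ell}\quad\text{and}\quad\norm{DT^n(x)-\id}>e^{-\ell/4}.$$
If $x\in E_{n,\ell}$, Taylor's formula shows that the points of $B(x,e^{-\ell/2})$ with $\Delta_n\leq e^{-\ell}$ lie in a slab of width $Ce^{-0.74\ell}$. They occupy a proportion at most $Ce^{-\ell/5}$ of this ball, so a covering argument gives $\mu(E_{n,\ell})\leq Ce^{-\ell/5}$. Thus, for each rational $\epsilon>0$, almost every point lies in only finitely many $E_{n,\ell}$ with $\ell\geq\epsilon n$.

For a typical $x$ there are $\epsilon>0$ and infinitely many $n$ such that $\ell=\floor{-\log\Delta_n(x)}\geq\epsilon n$. Fix a large such $n$. By (\ref{eq:subexp}) and Lemma \ref{lem:dist}, the maps $T^i$ with $\abs{i}\leq n$, and their inverses, have $C^2$ norm $e^{o(\ell)}$ on balls of radius $e^{-o(\ell)}$ around the corresponding points of the orbit. Since $x\notin E_{n,\ell}$, it follows that $\norm{DT^n-\id}\leq 2e^{-\ell/4}$ on $B(x,e^{-\ell/2})$.

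Let $\mathcal B=B(x,e^{-\ell/2}/4)$. By induction on $\abs{j}\leq e^{\ell/5}$, the map $T^{jn}$ sends $\mathcal B$ into $B(x,e^{-\ell/2})$, its derivative on $\mathcal B$ is within $Ce^{-\ell/20}$ of the identity, and
\begin{equation}\label{eq:drift}
\tfrac12\abs{j}\Delta_n(x)\leq d(T^{jn}x,x)\leq 2\abs{j}\Delta_n(x).
\end{equation}
Consequently $T^i$ is $e^{\ell/50}$-bi-Lipschitz on $\mathcal B$ for $\abs{i}\leq e^{\ell/5}$. If $\Delta_i(x)\leq e^{-2\ell}$ for some $1\leq i\leq e^{\ell/10}$, then
$$d(T^{in}x,x)\leq\sum_{0\leq h<n}d\bigl(T^{hi}(T^ix),T^{hi}x\bigr)\leq ne^{\ell/50-2\ell},$$
which contradicts (\ref{eq:drift}). Together with the bi-Lipschitz bound, this shows that $x$ is $(e^{\ell/10}/2,3\ell)$-good. So almost every point is $(e^{m/40},m)$-good for infinitely many $m$.

Let $\ell_0$ be large and $\ell_{j+1}=\lceil\exp\sqrt{\ell_j}\,\rceil$. A point that is $(e^{m/40},m)$-good with $\ell_{j-1}<m\leq\ell_j$ is $(2\ell_j^2,\ell_j)$-good. Hence there are a residue class $c$ modulo $3$ and a set of positive measure whose points are $(2\ell_j^2,\ell_j)$-good for infinitely many $j\equiv c$. Every iterate of such a point is $(\ell_j^2,\ell_j)$-good for infinitely many $j\equiv c$, and by ergodicity these iterates form a set of full measure. Since $\ell_{j+3}\geq\exp\exp\ell_j^2$, we may take $m_n=\ell_{c+3n}$ and $L_n=m_n^2$.
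\end{proof}

\section{Construction of the models: Theorem \ref{th:main}}

\subsection{The approximating systems}\label{sec:setup}

The mapping torus $\widehat N$ of $T$ is connected, because $T$ is ergodic. We write its points as $(x,t)$ with $0\leq t<1$. By a \emph{lift} we mean a closed orientable manifold $Y$ fibering over $\widehat N$, together with a flow $\psi^t$ that covers the suspension flow and an action of a compact connected Lie group $G$ that commutes with $\psi^t$. We require that the bundle be locally and equivariantly trivial, its fiber being a homogeneous space $X$ of $G$. The flow then preserves the volume of $Y$ given locally by $d\mu\,dt\,dg$, where $dg$ is the invariant measure of $X$. We denote its generator by $\partial_\psi$.

Fix a lift, and let
$$W=Y\times\T^2\times R\times P.$$
Let $\pi\colon W\to N$ be the map that records the coordinate $x$ of the image in $\widehat N$. It is measure-preserving and $\pi\circ\psi^1=T\circ\pi$. Most of this section is devoted to the following statement.

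\begin{proposition}\label{pro:main}
If $W$ is diffeomorphic to an open subset of a closed connected manifold $M$, then $T$ has a smooth model on $M$ which is isotopic to the identity.
\end{proposition}

Apply Theorem \ref{th:domain} to the fields $\partial_\psi$, $\partial_{\theta_1}$, $\partial_{\theta_2}$, where $\theta\in\T^2$, and identify $W$ with $U\subset M$. A \emph{stage} consists of
\begin{itemize}
\item a volume-preserving diffeomorphism $B$ of $W$ with compact support;
\item a smooth function $v\colon[0,1)\to(0,\infty)$ with integral $1$, which agrees with $v_0$ near both ends, and an open interval $A$ on which $v=1$;
\item a nonzero vector $\alpha\in\Q^2$.
\end{itemize}
The field $v(\eta)(\partial_\psi+\alpha\cdot\partial_\theta)$ is divergence-free and extends smoothly to $M$. Its time-one map $F_{v,\alpha}$ depends smoothly on $\alpha$. The \emph{map} of the stage is the diffeomorphism $f=BF_{v,\alpha}B^{-1}$ of $M$, and its \emph{projection} is $\Pi=\pi\circ B^{-1}$. Note that
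\begin{equation}\label{eq:semi}
\Pi\circ f=T\circ\Pi\quad\text{on a set of measure }\abs{A}.
\end{equation}
We describe two ways of improving a stage. In both, primes refer to the new stage.

\subsection{Correcting the speed}

\begin{proposition}\label{pro:speed}
Given a stage, $r\geq1$ and $\epsilon>0$, there is a stage such that $\abs{A'}>1-\epsilon$, $d_{C^r}(f,f')<\epsilon$, and $\Pi'=\Pi$ outside a set of measure at most $1-\abs{A}+\epsilon$.
\end{proposition}

\begin{proof}
Choose a basis of $\Z^2$ in which $\alpha=(a,0)$. We work in the annulus $\mathbb A=\T^1\times(0,1)$ with coordinates $(\theta_2,\eta)$. Let $\eta_1$ be close to $1$ and lie in an open interval on which $v$ equals a constant $c<1$. Put $\eta_0=\int_{\eta_1}^1(1-v)$. Then $\eta_0$ is small, $v=2$ near $[0,\eta_0]$, and $A\subset(\eta_0,\eta_1)$. Since $\int_0^1v=1$,
$$\int_{\eta_0}^{\eta_1}(v-1)\,d\eta=0.$$

Take disjoint closed arcs $J_\pm\subset\T^1$ with $\abs{J_+}$ close to $1$. Join the upper sides of the two rectangles $J_\pm\times[\eta_0,\eta_1]$ by a thin band of area $\tau$ in the region where $v=c$. Join their lower sides by a thin band of area $(1-c)\tau$ in the region where $v=2$. We do this so that the union is a smooth annulus winding once around $\mathbb A$.

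By Moser's theorem, this annulus is the image of an area-preserving embedding of $\T^1\times\overline{A'}$, homotopic to the inclusion, where $A'$ is an interval with $\abs{A'}>1-\epsilon$. We may arrange that each of the four pieces is the image of a set of the form $(\text{arc})\times\overline{A'}$, and that on the sets corresponding to the rectangles the embedding is affine and sends horizontal segments to vertical ones. Place $A'$ so that the areas below the annulus and below $\T^1\times A'$ agree. Then the embedding extends to an area-preserving diffeomorphism $\Theta$ of $\mathbb A$ with compact support. We let $\Theta$ act on $W$, leaving $p/\abs{p}$ and all the other coordinates unchanged.

Define $v'(\eta)=\int_{\T^1}v\circ\Theta(\theta_2,\eta)\,d\theta_2$. It is positive, has integral $1$, and agrees with $v$ near both ends. For $\eta\in A'$, the two rectangles contribute zero to $\int(v\circ\Theta-1)\,d\theta_2$ and the contributions of the two bands cancel. So $v'=1$ on $A'$.

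The preimage of $J_+\times A$ under $\Theta$ has the form $J\times A'$ for an arc $J$. Its area is at least $\abs{A}-\epsilon$, and on it $v\circ\Theta=v'=1$. Fix $\theta_*\in J$ and a large integer $q$, and put
$$b(\theta_2,\eta)=\frac{q}{v'(\eta)}\int_{\theta_*}^{\theta_2}\bigl(v\circ\Theta(\theta,\eta)-v'(\eta)\bigr)\,d\theta .$$
This is a smooth function on $\mathbb A$ with compact support, which vanishes on $J\times A'$. Let $V=\partial_\psi+a\partial_{\theta_1}$ and $S=\exp(bV)$. Then $S_*V=V$ and $S_*\partial_{\theta_2}=\partial_{\theta_2}+(\partial_{\theta_2}b)V$, whence
$$(\Theta S)_*\bigl(v'V+q^{-1}v'\partial_{\theta_2}\bigr)=vV+q^{-1}\Theta_*(v'\partial_{\theta_2}).$$
The field $\Theta_*(v'\partial_{\theta_2})$ is smooth on $M$ and does not depend on $q$. So the stage given by $B'=B\Theta S$, $v'$, $A'$ and $\alpha'=(a,1/q)$ satisfies $d_{C^r}(f,f')<\epsilon$ when $q$ is large. Finally, $\Theta$ does not change the coordinate in $Y$, and $S$ is the identity over $J\times A'$. This gives the claim about $\Pi'$.
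\end{proof}

\subsection{A sorting lemma}

Fix an interval $A$ with closure in $(0,1)$, and let
$$\Omega_0=(0,1)\times X\times\T^2\times A,\qquad\Omega=\Omega_0\times R.$$
We call the coordinate in $(0,1)$ the \emph{phase}. We will rearrange $\T^1\times\Omega$, whose first coordinate is denoted by $\xi$, using only maps that can later be made to commute with the dynamics.

Consider vector fields $Z=(\xi_0,\sigma,\fg,w,Z_P)$ on $\T^1\times\R\times X\times\T^2\times A$, where $\xi_0,\sigma\in\R$ and $w\in\R^2$ are constants, $\fg$ belongs to the Lie algebra of $G$, and $Z_P$ is divergence-free with compact support in $A$. Let $\varphi\colon R\to[0,1]$ be smooth, and let $b\in C_c^\infty(\T^1\times\Omega_0)$ be such that $\exp(tZ)(\supp b)\subset\T^1\times\Omega_0$ for $0\leq t\leq1$. We call the commutator
\begin{equation}\label{eq:elem}
\exp(b\fu)\exp(\varphi Z)\exp(-b\fu)\exp(-\varphi Z)
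\end{equation}
an \emph{elementary map}. It preserves volume. It is the product of $\exp(b\fu)$ and a conjugate of its inverse, and both factors are supported in $\T^1\times\Omega$.

\begin{lemma}\label{lem:sort}
Given $\epsilon,\delta>0$, there are a partition of $\Omega$ into sets $C_1,\dots,C_\nu$ of diameter less than $\delta$, a partition of $\T^1$ into equal arcs $I_1,\dots,I_\nu$, and a finite composition $K_0$ of elementary maps, such that
$$\sum_{a=1}^\nu\operatorname{vol}\bigl\{z\in I_a\times\Omega: K_0(z)\notin\T^1\times C_a\bigr\}<\epsilon.$$
Moreover, there is $\delta_1>0$ such that this remains true if each vector $w$ is replaced by any vector that is $\delta_1$-close to it modulo $\Z^2$.
\end{lemma}

\begin{proof}
Partition each of $\Omega_0$ and $R$ into at least two sets of equal measure and small diameter. Let $C_1,\dots,C_\nu$ be the products of these sets, arranging that $4$ divides $\nu$. The sets $I_a\times C_{a'}$ form a grid of cells $E\times D$, with $E\subset\T^1\times\Omega_0$ and $D\subset R$. We want to approximate a map that sends each $I_a\times C_{a'}$ onto $I_{a'}\times C_a$. This permutation of the cells is even.

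First allow in (\ref{eq:elem}) the discontinuous data $b=t1_E$ and $\varphi=1_D$, where $E$ and $D$ are compact sets, $E$ is disjoint from $E'=\exp Z(E)$, and $D$ is disjoint from $D'=\exp(t\fu)(D)$. A direct computation shows that the commutator then acts as a cycle
\begin{equation}\label{eq:cycle}
E\times D\to E\times D'\to E'\times D\to E\times D,
\end{equation}
and is the identity elsewhere.

Now let $E\neq E'$ and $D\neq D'$ be sets of the grid. Any point of $\T^1\times\Omega_0$ can be sent to any other by a map $\exp Z$, along a path whose phase stays in $(0,1)$. Using density points and exhaustion, we can write $E$, modulo a null set, as a disjoint union of compact sets $E_i$ whose images under suitable maps $\exp Z_i$ partition $E'$. By ergodicity, $D$ is likewise a union of compact sets $D_j$ whose images under suitable maps $\exp(t_j\fu)$ partition $D'$. The cycles associated with the products $E_i\times D_j$ have disjoint supports. Their finite products therefore converge in measure to a map that acts on the cells as in (\ref{eq:cycle}) and is the identity elsewhere. Such $3$-cycles generate the alternating group of the grid.

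Hence some finite product of commutators with discontinuous data satisfies the inequality with $\epsilon/2$ in place of $\epsilon$. This product depends continuously, in measure, on the classes of the vectors $w$ in $\T^2$, which provides $\delta_1$. Finally, replace each $b$ and each $\varphi$ by a smooth function that agrees with it outside a set of small measure. This changes the product only on a set of small measure, uniformly in the vectors $w$.
\end{proof}

\subsection{Absorbing the extra coordinates}

\begin{proposition}\label{pro:absorb}
Given a stage, $r\geq1$ and $\epsilon>0$, there are a stage with the same $v$ and $A$, and a measurable map $\Phi\colon N\to M$, such that
\begin{enumerate}
\item $d_{C^r}(f,f')<\epsilon$;
\item $d(\Pi'(z),\Pi(z))<\epsilon$ outside a set of measure at most $\epsilon$;
\item $d(z,\Phi(\Pi'(z)))<\epsilon$ outside a set of measure at most $1-\abs{A}+8\epsilon$.
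\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $\epsilon$ is small. Apply Lemma \ref{lem:sort} with $\epsilon^2$ and with a small number $\delta$, to be specified in Step 4 in terms of $B$ and $\epsilon$ only. Fix $\kappa\in C_c^\infty(A)$ equal to $1$ near the supports of all the fields $Z_P$ involved, and near the projections to $A$ of the supports of all the functions $b$.

Every line of irrational slope has a bounded segment that is $\delta_1/2$-dense in $\T^2$. So, after changing $\alpha$ as little as we wish, there is a neighborhood $\mathcal N$ of $\alpha$ with the following property: for any $\alpha'\in\mathcal N$, the vectors $w$ in Lemma \ref{lem:sort} can be taken in $\R\alpha'$ and of uniformly bounded length. This change does not affect $\Pi$.

We will make one conjugation for each scale $n\geq n_0$ of Lemma \ref{lem:scales}, where $n_0$ is large. Below, $C$ denotes constants that may depend on the choices made so far but not on $n$ or $n_0$. At scale $n$ we write
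$$m=m_n,\qquad J=\floor{L_n/3},\qquad q=\floor{\epsilon^2J},\qquad\Lambda=\lceil e^{C_1m}\rceil,$$
where the constant $C_1$ will be fixed in Step 2.

\smallskip
\emph{Step 1: towers in $N$.} Take the open simplices of a fine triangulation of $N$. Near each of them choose coordinates in which $\mu$ is Lebesgue measure, and an equivariant trivialization of $Y$ over $\{t=0\}$. Divide the simplices by a grid of side $e^{-2m}$ into \emph{large cells}, and by a grid of side $e^{-20m}$ into \emph{small cubes}, ignoring the incomplete small cubes.

We construct recursively a family $\mathcal Q_n$ of small cubes and a finite partition $\mathcal P_n$ of $N$, starting from the trivial partition $\mathcal P_{n_0-1}$. The sets $T^iQ$, with $Q\in\mathcal Q_n$ and $0\leq i<J$, are called \emph{levels}, and $S_n$ denotes their union. The partition $\mathcal P_n$ is generated by $\mathcal P_{n-1}$ and the sets
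\begin{equation}\label{eq:atoms}
T^i\{x\in Q:\Lambda x_1\in I_a \bmod 1\},\qquad Q\in\mathcal Q_n,\quad 0\leq i<J,\quad 1\leq a\leq\nu.
\end{equation}
Put $V_n=N\sm\bigcup_{j<n}S_j$. We require that
\begin{enumerate}
\item[(a)] each $Q\in\mathcal Q_n$ contains a $(J,m)$-good point;
\item[(b)] the levels are disjoint, and each lies in one atom of $\mathcal P_{n-1}$;
\item[(c)] for each $Q\in\mathcal Q_n$, at least $\epsilon J$ of the levels $T^iQ$ lie in $V_n$.
\end{enumerate}
Let $E_n$ be the set of $(L_n,m_n)$-good points $x\in V_n$ such that every orbit segment of length $J$ through $x$ has at least $\epsilon J$ points in $V_n$. We also require that
\begin{equation}\label{eq:cover}
\mu(S_n\cap E_n)\geq\tfrac1{10}\mu(E_n)-2^{-n}.
\end{equation}

Call a small cube $Q$ \emph{regular} if it satisfies (a) and each $T^iQ$, $\abs{i}\leq J$, lies in one large cell and in one atom of $\mathcal P_{n-1}$. Note that (a) and Lemma \ref{lem:dist} imply that these sets have diameter less than $e^{-17m}$. The boundaries of the atoms of $\mathcal P_{n-1}$ consist of at most $e^{CL_{n-1}}$ images of faces of boxes under maps with Lipschitz constant at most $e^{CL_{n-1}}$. So the points $x$ for which some $T^jx$, $\abs{j}\leq2J$, is within $e^{-17m}$ of the boundary of a large cell or of an atom form a set of measure at most
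$$CJe^{-17m}\bigl(e^{2m}+e^{CL_{n-1}}\bigr)\leq2^{-n}.$$
For any other $x\in E_n$, the small cubes containing $T^{-i}x$, $0\leq i<J$, are regular.

Mark each large cell independently with probability $1/J$. Select a regular cube $Q$ if its large cell is marked and those containing $T^iQ$, $0<\abs{i}\leq J$, are not. The selected cubes satisfy (a) and (b). For $x$ as above, the points $T^jx$ with $\abs{j}\leq 2J$ lie in distinct large cells. Hence $x$ belongs to a level with probability at least $J\cdot J^{-1}(1-1/J)^{2J}\geq1/10$, and some outcome satisfies (\ref{eq:cover}). Discarding the cubes that violate (c) removes no point of $E_n$. This defines $\mathcal Q_n$.

The sets $S_n\cap V_n$ are pairwise disjoint. By (c) and (\ref{eq:cover}) it follows that
\begin{equation}\label{eq:sum}
\sum_n\mu(S_n)\leq1/\epsilon\quad\text{and}\quad\sum_n\mu(E_n)<\infty.
\end{equation}
If $\bigcap_nV_n$ had measure greater than $\epsilon$, then by Lemma \ref{lem:scales} and the ergodic theorem almost all of its points would belong to infinitely many $E_n$. This contradicts (\ref{eq:sum}). So there is $n_1\geq n_0$ such that
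\begin{equation}\label{eq:most}
\mu(S_{n_0}\cup\dots\cup S_{n_1})>1-2\epsilon.
\end{equation}

\smallskip
\emph{Step 2: the conjugacy at scale $n$.} Put $\alpha_{n_0}=\alpha$. Given $\alpha_n\in\Q^2\cap\mathcal N$, let $\chi$ be a primitive integer linear form vanishing on $\alpha_n$. Choose $e\in\Z^2$ with $\chi(e)=1$ and $\abs{e}\leq2\abs{\chi}$, and let
$$\alpha_{n+1}=\alpha_n+e/q,\qquad F=F_{v,\alpha_{n+1}}.$$
The denominator of $\alpha_n$ is at most $C\prod_{j<n}L_j$, so $\abs{\chi}\leq L_{n-1}^2$. By (\ref{eq:scales}), all the vectors $\alpha_n$ remain in $\mathcal N$. We call $s=\chi(\theta)\bmod1$ the \emph{clock}. Over $A$, the map $F$ adds $1/q$ to $s$. We take the vectors $w$ of Lemma \ref{lem:sort} in $\R\alpha_n$, so that they do not move the clock.

For $Q\in\mathcal Q_n$, the map $(x,t,g)\mapsto\psi^t(x,0,g)$ gives volume-preserving coordinates $Q\times(0,J)\times X$ on an open subset of $Y$, which we call a \emph{tower}. The towers are disjoint. Since $\psi^t$ commutes with $G$, its derivative along the fibers is bounded. So above the orbit of a good point the derivatives of the iterates of $\psi^{\pm1}$ are at most $CJe^m\leq e^{2m}$. By Lemma \ref{lem:dist}, the tower coordinates and their inverses have derivatives of order at most $r+1$ bounded by $e^{Cm}$. For a point of $W$ over a tower and over $A$, with $t\notin\Z$, put
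$$\xi=\Lambda x_1\bmod1,\qquad \zeta=\bigl(t-\floor t,\ g,\ \theta-\floor t\alpha_{n+1},\ p\bigr),\qquad (\zeta,\varrho)\in\Omega.$$
These quantities are invariant under $F$ as long as the orbit stays in the tower.

Let $Q'\subset Q$ be the concentric cube of relative volume $1-\epsilon^2$. By rescaling fixed functions, choose $\beta_0,\beta\in C_c^\infty(Q)$ with $\beta_0=1$ near $\overline{Q'}$ and $\beta=1$ near $\supp\beta_0$. Choose also functions $\omega_0,\omega$ on $\R$, with derivatives bounded independently of $n$, such that
\begin{align*}
\omega_0&=1\text{ on }[3,J-q-3], & \supp\omega_0&\subset(2,J-q-2),\\
\omega&=1\text{ on }[1,J-q-1], & \supp\omega&\subset(0,J-q).
\end{align*}
For each elementary map in $K_0$, with data $b,\varphi,Z$, define on $\{0<s<1\}$
\begin{align*}
\til b&=\beta_0(x)\,\omega_0(\floor t-qs)\,b(\xi,\zeta),\\
\til Z&=\kappa\,(\sigma\partial_\psi+\fg+w\cdot\partial_\theta)+Z_P
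+\frac{\xi_0}{\Lambda}\,\omega(t-qs)\Bigl(\beta\,\partial_{p_1}(p_1\kappa)\,\partial_{x_1}-(\partial_{x_1}\beta)\,p_1\kappa\,\partial_{p_1}\Bigr).
\end{align*}
The function $\til b$ and the last term of $\til Z$ are extended by zero outside the towers. Note that $\til b$ is smooth, since $b$ vanishes when the phase is near $0$ or $1$.

Fix $C_1$ so large that the last term of $\til Z$ has $C^{r+1}$ norm at most $1$ and $1/\Lambda$ is negligible compared with the side of $Q$. Then $\norm{\til b}_{C^{r+1}}\leq e^\tau$ for some $\tau\leq Cm$. By (\ref{eq:magnify}),
$$\exp(\pm\til b\fu)=\exp(\tau\kappa\fa)\exp(\pm e^{-\tau}\til b\fu)\exp(-\tau\kappa\fa).$$
Let $K$ be obtained from $K_0$ by replacing each $b$ and $Z$ with $\til b$ and $\til Z$. By the last formula,
$$K=\exp Y_h\circ\dots\circ\exp Y_1,$$
where $h$ does not depend on $n$, and each $Y_i$ is one of the fields $\pm\tau\kappa\fa$, $\pm e^{-\tau}\til b\fu$, $\pm\varphi\til Z$. These fields are divergence-free, are supported over $\supp\kappa$, preserve the clock, and satisfy $\norm{Y_i}_{C^{r+1}}\leq Cm$. They are also invariant under $F$ as long as the clock does not cross $0$, because $F$ preserves $t-qs$.

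Along the trajectories of $\til Z$ that start in $\supp\til b$, and for times in $[0,1]$, we have $\kappa=\beta=\omega=1$. These trajectories therefore keep $x$ in $Q$ and $\floor t$ constant, and in the coordinates $(\xi,\zeta)$ they are trajectories of $Z$. Recalling the form of (\ref{eq:elem}), we obtain:
\begin{enumerate}
\item[(i)] $K$ is the identity outside $\pi^{-1}(S_n)$, and preserves the preimage under $\pi$ of each level;
\item[(ii)] at points over $A$ with $x\in Q'$ and $3\leq\floor t-qs\leq J-q-3$, the map $K$ acts on $(\xi,\zeta,\varrho)$ as $K_0$.
\end{enumerate}

Let $a_n=2^{-n-2}\epsilon$. Choose functions $\lambda_1,\dots,\lambda_h\colon[0,1]\to[0,1]$ equal to $0$ near the endpoints and to $1$ on $[a_n,1-a_n]$, with $j$-th derivatives bounded by $C_ja_n^{-j}$. We arrange that $\lambda_i=1$ on the $a_n/4h$-neighborhood of $\supp\lambda_{i+1}$, and that $\lambda_1=0$ within $a_n/4h$ of the endpoints. Note that $1/q$ is much smaller than $a_n/4h$. Define
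$$H_n=\exp(\lambda_h(s)Y_h)\circ\dots\circ\exp(\lambda_1(s)Y_1).$$
This is a volume-preserving diffeomorphism of $W$, supported over $\supp\kappa$. It preserves the clock, and it equals $K$ outside the \emph{window} $\{s\notin[a_n,1-a_n]\}$.

\smallskip
\emph{Step 3: the size of the perturbation.} Near any value of $s$, there is at most one $i$ with $\lambda_i(s+1/q)\neq\lambda_i(s)$. If there is none, then $H_nFH_n^{-1}=F$ there. If there is one, then the factors of $H_n$ with larger index are the identity, and those with smaller index commute with $F$. Hence
$$H_nFH_n^{-1}=F\circ\exp\bigl((\lambda_i(s+1/q)-\lambda_i(s))\,Y_i\bigr).$$
Since $\abs{\chi}/a_n\leq L_{n-1}^3$ and $\abs{\alpha_{n+1}-\alpha_n}\leq2\abs{\chi}/q$, we conclude that
$$d_{C^r}\bigl(H_nF_{v,\alpha_{n+1}}H_n^{-1},\,F_{v,\alpha_n}\bigr)\leq L_{n-1}^C\,\frac{m_n}{L_n}.$$
Moreover $\norm{\lambda_i(s)Y_i}_{C^{r+1}}\leq L_{n-1}^Cm_n\leq L_n$, so $\norm{H_n}_{r+1}\leq e^{CL_n}$. It follows that $\norm{BH_{n_0}\cdots H_{n-1}}_{r+1}\leq e^{CL_{n-1}}$.

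The new stage is given by $B'=BH_{n_0}\cdots H_{n_1}$ and $\alpha'=\alpha_{n_1+1}$. By (\ref{eq:conj}) and (\ref{eq:scales}), these conjugations change the map of the stage, in the $C^r$ distance, by at most
$$\sum_{n\geq n_0}\frac{e^{CL_{n-1}}}{\exp\exp L_{n-1}}.$$
This proves (1) if $n_0$ is large.

\smallskip
\emph{Step 4: the new projection.} For $z\in M$, let $z_{n_0}=B^{-1}(z)$ and $z_{n+1}=H_n^{-1}(z_n)$. Each $z_n$ is distributed according to the volume, and
$$\Pi(z)=\pi(z_{n_0}),\qquad\Pi'(z)=\pi(z_{n_1+1}).$$
Outside a set of measure at most $\sum2a_n\leq\epsilon$, no $z_n$ lies in the $n$-th window. For such $z$, property (i) shows that $\pi(z_n)$ and $\pi(z_{n+1})$ either coincide or lie in the same level. In both cases they are $e^{-m_n}$-close, which gives (2). By (b), they also lie in the same atom of $\mathcal P_{n-1}$.

To a set of the form (\ref{eq:atoms}) at scale $n$ we associate the \emph{target}
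$$\{x\in Q,\ \floor t=i,\ (\zeta,\varrho)\in C_a\}\subset W.$$
Its diameter is at most $C_2(\delta+e^{-m_n})$, where $C_2$ depends only on $W$. Indeed, the levels are small, and changing the phase or $g$ amounts to moving by $\psi^t$ or by $G$, which commute. We choose $\delta$, and then $n_0$, so that the images of the targets under $B$ have diameter less than $\epsilon$ in $M$. If $n\leq n_1$ is the first index with $x\in S_n$, let $\Phi(x)$ be a fixed point of the image under $B$ of the target associated with the set (\ref{eq:atoms}) at scale $n$ that contains $x$. Elsewhere define $\Phi$ arbitrarily.

Let $\mathcal E_n$ be the set of points $y\in\pi^{-1}(S_n)$, over $A$ and outside the window, such that $H_n(y)$ is not in the target associated with $\pi(y)$ at scale $n$. The conditions in (ii) fail on a proportion at most $3\epsilon^2$ of $\pi^{-1}(S_n)$. The distribution of $\xi$ on $Q$ has density at most $2$, so the exceptional set of Lemma \ref{lem:sort} accounts for a proportion at most $2\epsilon^2$. By (\ref{eq:sum}), the measures of the sets $\mathcal E_n$ add up to at most $5\epsilon$.

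In view of (\ref{eq:most}), the following holds for all $z$ outside a set of measure at most $1-\abs{A}+8\epsilon$: the point $z_{n_0}$ lies over $A$, its projection lies in some $S_n$ with $n\leq n_1$, no $z_j$ lies in the $j$-th window, and no $z_{j+1}$ lies in $\mathcal E_j$. For such $z$, take the first $n$ with $\pi(z_{n_0})\in S_n$. By (i) we have $z_n=z_{n_0}$, so $z_{n_0}=H_n(z_{n+1})$ lies in the target associated with $\pi(z_{n+1})$. Furthermore, $n$ is also the first index with $\pi(z_{n+1})\in S_n$, and $\Pi'(z)$ lies in the same atom of $\mathcal P_n$ as $\pi(z_{n+1})$. Thus $z$ and $\Phi(\Pi'(z))$ belong to the image under $B$ of the same target. This proves (3).
\end{proof}

\subsection{Proof of Proposition \ref{pro:main}}

Start from a stage with $B=\id$ and $v=v_0$, whose map $f_0$ is the time-one map of a flow on $M$. We define stages, with maps $f_j$, projections $\Pi_j$ and intervals $A_j$, and maps $\Phi_j\colon N\to M$ for $j\geq 1$. To pass from $j$ to $j+1$, apply Proposition \ref{pro:speed} and then Proposition \ref{pro:absorb}, both with $r=j+1$ and with very small values of $\epsilon$. We can arrange that, for $j\geq 1$,
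\begin{itemize}
\item $\abs{A_j}>1-2^{-j}$ and $d_{C^j}(f_j,f_{j-1})<2^{-j}$;
\item $d(z,\Phi_j\Pi_j(z))<2^{-j}$ outside a set of measure $2^{2-j}$;
\item outside a set of measure $2^{2-j}$, we have $d(\Pi_{j+1},\Pi_j)<2^{-j}$, and also $d(\Phi_i\Pi_{j+1},\Phi_i\Pi_j)<2^{-j}$ for all $1\leq i\leq j$.
\end{itemize}
The last item uses Lusin's theorem and the fact that all projections are measure-preserving. We also keep all the maps $f_j$ in a closed $C^1$-neighborhood of $f_0$ that consists of diffeomorphisms isotopic to $f_0$.

Then $f_j$ converges in the $C^\infty$ topology to a volume-preserving diffeomorphism $f$ isotopic to the identity, and $\Pi_j$ converges almost everywhere to a measure-preserving map $\Pi\colon M\to N$. By Lusin's theorem again, $\Pi_jf_j\to\Pi f$ and $\Phi_i\Pi_j\to\Phi_i\Pi$ in measure. So (\ref{eq:semi}) gives $\Pi\circ f=T\circ\Pi$ almost everywhere. Summing the errors, we see that $d(z,\Phi_i\Pi(z))\leq 2^{2-i}$ outside a set of measure $2^{4-i}$. Hence $\Phi_i\circ\Pi$ converges almost everywhere to the identity of $M$. It follows that $\Pi$ is injective on a set of full measure, so it is an isomorphism between $f$ and $T$. \qed

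\subsection{Proof of Theorem \ref{th:main}}

Suppose first that $N$ is orientable and $T$ preserves orientation, so that $\widehat N$ is orientable. Let $Y$ be its bundle of oriented orthonormal frames, let $G=\mathrm{SO}(k+1)$, and lift the suspension flow by parallel transport. This is a lift in the sense of \S\ref{sec:setup}. The manifold $\Sigma=Y\times\T^2\times R$ is parallelizable, of dimension $n=(k+1)(k+2)/2+5$.

If $d=\dim M\geq2n+1=(k+1)(k+2)+11$, then $\Sigma$ embeds in $\R^d$. Its normal bundle is stably trivial and has rank greater than $n$, so it is trivial. Taking $P$ of dimension $d-n$, we see that $W=\Sigma\times P$ is diffeomorphic to an open subset of a chart of $M$, and Proposition \ref{pro:main} applies.

In the general case, let $\til N\to\widehat N$ be the orientation double cover. Let $Y$ be the quotient of $\til N\times S^2$ by the involution that acts as the deck transformation on the first factor and as the antipodal map on the second. Both maps reverse orientation, so $Y$ is orientable. With $G=\mathrm{SO}(3)$ acting on $S^2$ and the flow induced from $\til N$, it is a lift. If $P$ is a disk, then $W$ is an open subset of $Y\times\T^2\times R\times S^2$, which is a closed connected orientable manifold of dimension $k+10$. By Proposition \ref{pro:main}, $T$ has an orientation-preserving smooth model on this manifold. Applying the first case to that model completes the proof. \qed

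\begin{thebibliography}{99}

\bibitem{anosov} D. V. Anosov, \emph{Existence of smooth ergodic flows on smooth manifolds}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{38} (1974), 518--545.

\bibitem{ak} D. V. Anosov and A. B. Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. \textbf{23} (1970), 1--35.

\bibitem{avila} A. Avila, \emph{Distortion elements in $\mathrm{Diff}^\infty(\R/\Z)$}, arXiv:0808.2334.

\bibitem{bgh} P. Berger, N. Gourmelon and M. Helfter, \emph{Every diffeomorphism is a total renormalization of a close to identity map}, arXiv:2210.09064.

\bibitem{bfk} M. Brin, J. Feldman and A. Katok, \emph{Bernoulli diffeomorphisms and group extensions of dynamical systems with non-zero characteristic exponents}, Ann. of Math. \textbf{113} (1981), 159--179.

\bibitem{dp} D. Dolgopyat and Ya. Pesin, \emph{Every compact manifold carries a completely hyperbolic diffeomorphism}, Ergodic Theory Dynam. Systems \textbf{22} (2002), 409--435.

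\bibitem{fk} B. Fayad and A. Katok, \emph{Analytic uniquely ergodic volume preserving maps on odd spheres}, arXiv:1309.3137.

\bibitem{fsw} B. Fayad, M. Saprykina and A. Windsor, \emph{Non-standard smooth realizations of Liouville rotations}, Ergodic Theory Dynam. Systems \textbf{27} (2007), 1803--1818.

\bibitem{fw} M. Foreman and B. Weiss, \emph{A symbolic representation for Anosov--Katok systems}, arXiv:1508.00627.

\bibitem{gs} R. E. Greene and K. Shiohama, \emph{Diffeomorphisms and volume-preserving embeddings of noncompact manifolds}, Trans. Amer. Math. Soc. \textbf{255} (1979), 403--414.

\bibitem{katok} A. Katok, \emph{Bernoulli diffeomorphisms on surfaces}, Ann. of Math. \textbf{110} (1979), 529--547.

\bibitem{kt} A. Koropecki and F. A. Tal, \emph{Area-preserving irrotational diffeomorphisms of the torus with sublinear diffusion}, Proc. Amer. Math. Soc. \textbf{142} (2014), 3483--3490.

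\bibitem{moser} J. Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math. Soc. \textbf{120} (1965), 286--294.

\bibitem{openai-banach} OpenAI, \emph{A smooth three-torus diffeomorphism with simple Lebesgue spectrum}, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem{openai-model} OpenAI, \emph{A zero-entropy system without a smooth positive-volume model}, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem{pesin} Ya. B. Pesin, \emph{Characteristic Lyapunov exponents and smooth ergodic theory}, Russian Math. Surveys \textbf{32} (1977), no.~4, 55--114.

\end{thebibliography}

\end{document}
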